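\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Vertex Operator Algebras and a Converse to Zhu's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a unitary, strongly local vertex operator algebra is $C_2$-cofinite if and only if its partition function satisfies a modular linear differential equation. If the partition function is modular invariant then the algebra is also rational and holomorphic. Without unitarity, we show that a self-dual vertex operator algebra of CFT type is holomorphic if and only if all of its genus one 1-point functions are modular forms. Its $C_2$ quotient then vanishes above weight $3C/4$, where $C$ is the central charge. The proofs compare the two channels of a genus one two point function. We apply the results to the theories of Schellekens and to Witten's extremal theories.
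\end{abstract}

\maketitle

\section{Introduction}
Much of the theory of Vertex Operator Algebras (VOAs) rests on Zhu's $C_2$-cofiniteness condition, which implies that the partition function satisfies a Modular Linear Differential Equation (MLDE) \cite{Z}. Attempts at classification usually run in the opposite direction. Mathur, Mukhi and Sen \cite{MMS} start from an MLDE. Tuite \cite{T}, and later Tuite and Van \cite{TV}, derive one for exceptional VOAs from a condition on Casimir vectors. The theories of Schellekens \cite{S} and the extremal theories of Witten \cite{W} are specified by unitarity and modular invariance. In each case one would like to know that the VOA is finite in Zhu's sense. Some hypothesis is needed: the simple affine VOAs of Deligne's series at level $-h^\vee/6-1$ satisfy the second order equation of \cite{T} but are not $C_2$-cofinite \cite{AK}.

In this paper we prove that a unitary, strongly local VOA is $C_2$-cofinite if and only if its partition function satisfies an MLDE (Theorem \ref{theorem:main}). Nothing is assumed about its modules, and it need not be finitely generated to begin with. If the partition function is modular invariant then the VOA is also rational and is its own only simple module (Theorem \ref{theorem:invariant}). This uses a second converse, which needs no unitarity: a self-dual VOA of CFT type is holomorphic as soon as all of its 1-point functions are modular forms (Theorem \ref{theorem:holomorphic}). Strong locality is the condition of \cite{CKLW} that the fields generate a conformal net. It is conjectured there to hold for every simple unitary VOA, and it is verified for the affine, Virasoro and lattice examples and the Moonshine module. See also \cite{OA} for the rational, $C_2$-cofinite case.

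The closest earlier attempt at a converse is due to Gaberdiel \cite{G}, who proposed that an MLDE of order $s$ forces $L_{-2}^s\one\in C_2(V)$. Gaiotto \cite{Ga} showed that this fails as stated; see also \cite{GK}. The results of \cite{Mc,WY} relating modular invariance to rigidity and rationality assume $C_2$-cofiniteness, while \cite{SY} treats $C_2$-cofiniteness for rational VOAs generated in low weight. We do not prove rationality for a general MLDE, and we do not decide whether Witten's theories exist.

\section{Holomorphic Vertex Operator Algebras from Modular Constraints}
\subsection{Vertex Operator Algebras.}
Throughout, $V=\bigoplus_{n\ge0}V_n$ is a VOA of central charge $C$ with $V_0=\mathbb{C}\one$ and a non-degenerate symmetric invariant bilinear form $\langle\,,\rangle$, with $\langle\one,\one\rangle=1$. Thus $V$ is simple and $L_1V_1=0$ \cite{Li}. We put $k=C/24$. For homogeneous $a$ with $Y(a,z)=\sum a_nz^{-n-1}$ let $a(m)=a_{m+\wt a-1}$, which lowers weights by $m$, and extend this notation linearly. Invariance reads
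\begin{equation}
\langle a(m)b,c\rangle=(-1)^{\wt a}\sum_{j\ge0}\frac1{j!}\langle b,(L_1^ja)(-m)c\rangle.\label{eq:adjoint}
\end{equation}
The space $C_2(V)$ is spanned by the vectors $a_{-n}b$ with $n\ge2$, and $V$ is $C_2$-cofinite if it has finite codimension. We call $V$ holomorphic if it is $C_2$-cofinite and rational and is its own only simple module.

Let $Y[a,z]=Y(e^{zL_0}a,e^z-1)$ be Zhu's square bracket operators, with conformal vector $\tilde\omega=\omega-k\one$ and $L[0]$ grading $V=\bigoplus V_{[w]}$. For $q=e^{2\pi i\tau}$ put
\begin{align*}
Z(a,\tau)&=\Tr_V a(0)q^{L_0-k},\qquad Z(\tau)=Z(\one,\tau),\\
F(a_1,z_1;\dots;a_n,z_n;\tau)&=\Tr_V Y(e^{z_1L_0}a_1,e^{z_1})\cdots Y(e^{z_nL_0}a_n,e^{z_n})q^{L_0-k}.
\end{align*}
Suppose that every $Z(a,\tau)$ converges on the upper half plane $\mathbb{H}$. Zhu's reduction formulas \cite[\S4.3]{Z} need no finiteness assumption. They show that $F$ converges for $\re z_1>\dots>\re z_n>\re z_1-2\pi\im\tau$ and continues to a meromorphic function which is symmetric in the pairs $(a_j,z_j)$ and translation invariant. It is elliptic for the lattice $2\pi i(\mathbb{Z}+\tau\mathbb{Z})$, with poles only at coincident points, where its expansions are given by $Y[\,,]$.

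In particular, with $\zeta=e^z$,
\begin{equation}
F(a,z;b,0;\tau)=Z(Y[a,z]b,\tau)=\sum_{n,n'\ge0}t_{nn'}\,q^{n-k}\zeta^{n-n'},\label{eq:2pt}
\end{equation}
where $t_{nn'}=\Tr_{V_n}a(n'-n)b(n-n')$. The first expansion holds near $z=0$ and the second for $1<|\zeta|<|q|^{-1}$. The Weierstrass function of the lattice is
\begin{equation}
\wp=\frac1{12}+\frac{\zeta}{(1-\zeta)^2}+\sum_{n\ge1}q^n\sum_{d|n}d\,(\zeta^d+\zeta^{-d}-2).\label{eq:wp}
\end{equation}
An elliptic function with poles only on the lattice is a finite combination of $1,\wp,\wp',\wp'',\dots$. The coefficients are $\mathbb{C}[E_4,E_6]$-linear combinations of its Laurent coefficients at $z=0$, where $E_4,E_6$ are the Eisenstein series.

\subsection{Genus Zero Constraints from the $C_2$ Quotient}
Call a non-zero primary vector $u\in V_N$ a \emph{gap vector} if its modes from $V_n$ to $V_{n'}$ vanish whenever $n+n'<N$. We construct such vectors from the dual of $V/C_2(V)$, a space which is interpreted through genus zero correlation functions in \cite{GG}.

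\begin{lemma}\label{lemma:gap}
If $V_n\not\subset C_2(V)$ then $V\otimes V$ has a gap vector of weight $N\ge n$. If $\theta$ is an antilinear involutive automorphism of $V$, this vector can be chosen fixed by $\theta\otimes\theta$.
\end{lemma}

\textbf{Proof.} Let $X=C_2(V)^\perp$. By (\ref{eq:adjoint}), every $v\in X$ satisfies
\begin{equation}
a(m)v=0\quad\text{for all homogeneous $a$ and all } m>\wt a.\label{eq:kill}
\end{equation}
The images of $L_{-1}$ and of $L_{-j}$ for $j\ge3$ lie in $C_2(V)$, and $L_{-2}$ preserves $C_2(V)$. Hence $L_2$ preserves $X$ and every other $L_j$ with $j>0$ annihilates it.

Choose $0\ne v\in X\cap V_n$. Since $\theta X=X$ we may take $\theta v=v$. Let $l\le n/2$ be maximal with $L_2^lv\ne0$ and put
\begin{equation*}
u=\sum_{j=0}^l(-1)^jL_2^jv\otimes L_2^{l-j}v.
\end{equation*}
This is non-zero of weight $N=2n-2l\ge n$. The sum for $L_2u$ telescopes to zero, so $u$ is primary.

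Since $(a\otimes b)(m)=\sum_ja(j)\otimes b(m-j)$, the vector $u$ satisfies (\ref{eq:kill}) in $V\otimes V$. Thus for homogeneous $c\in V\otimes V$, every coefficient of $Y(u,z)c=e^{zL_{-1}}Y(c,-z)u$ has weight at least $N-\wt c$. \qed

\subsection{Genus One Constraints from Modular Invariance}
For $a\in V_{[w]}$ put
\begin{equation*}
\tilde Z(a,\tau)=\tau^{-w}Z(a,-1/\tau),\qquad\tilde Z(\tau)=Z(-1/\tau).
\end{equation*}
We call $V$ \emph{modular} if every $Z(a,\tau)$ converges on $\mathbb{H}$ and equals $\tilde Z(a,\tau)$. Tensor powers of a modular VOA are modular.

By a modular form we mean a holomorphic function on $\mathbb{H}$ which transforms under $SL(2,\mathbb{Z})$ with a character and has at worst a pole at $q=0$. The valence formula shows that a non-zero form of weight $w$ has order at most $w/12$ in $q$. The standard generators of $SL(2,\mathbb{Z})$ satisfy
\begin{equation}
S=TSTST,\qquad S^2=-1.\label{eq:ST}
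\end{equation}
Hence if $V$ is modular then $C\in8\mathbb{Z}$, and for $a\in V_{[w]}$ the function $Z(a,\tau)$ is a modular form of weight $w$. Its character $\rho$ is independent of $a$, and it vanishes if $w$ is odd.

\begin{theorem}\label{theorem:bound}
If $V$ is modular then $V_n\subset C_2(V)$ for all $n>3C/4$.
\end{theorem}

\textbf{Proof.} We show that a gap vector $u$ in a modular VOA has weight $N\le 9k=3C/8$. Applying this to $V\otimes V$ and using Lemma \ref{lemma:gap} then gives the result.

Choose $b\in V_{[N]}$ with $\langle u,b\rangle\ne0$ and put $G(z,\tau)=F(u,z;b,0;\tau)$. The leading term of $G$ at $z=0$ is $\pm\langle u,b\rangle Z(\tau)z^{-2N}$. Its Laurent coefficients are modular forms, so that
\begin{equation*}
G\left(\frac z{c\tau+d},\gamma\tau\right)=\rho(\gamma)(c\tau+d)^{2N}G(z,\tau)
\end{equation*}
for $\gamma\in SL(2,\mathbb{Z})$ with bottom row $(c,d)$.

The three half periods are permuted transitively, so for generic $\tau$ the function $G$ vanishes at each of them to the same order $j\ge0$. It has $2N$ zeros, so $3j\le2N$. The product of the values of $\partial_z^jG$ at the three half periods is therefore a non-zero modular form of weight $3(2N+j)\le8N$.

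In (\ref{eq:2pt}) we have $t_{nn'}=0$ for $n+n'<N$. Hence the values at $\zeta=\pm q^{-1/2}$ have order at least $N/2-k$. By (\ref{eq:wp}) the value at $\zeta=-1$ has order at least $-k$. Thus $N-3k\le8N/12$, that is, $N\le9k$. \qed

\subsection{Module Structure.}
We next move a module insertion around the torus. This idea comes from the proofs of rigidity in \cite{H1,Mc}, but here it can be carried out with formal series.

\begin{lemma}\label{lemma:module}
Let $V$ be modular and let $M\ne0$ be an ordinary module with integral weights and lowest weight $h$. Then $h=0$ and $L_{-1}M_0=0$.
\end{lemma}

\textbf{Proof.} The module $W=M\oplus M'$, where $M'$ is the contragredient, has a non-degenerate symmetric invariant form. For $\xi,\xi'\in W$ and $a\in V$ define $Y(\xi,z)a=e^{zL_{-1}}Y(a,-z)\xi$, and define $Y(\xi,z)\xi'\in V((z))$ by
\begin{equation*}
\langle Y(\xi,z)\xi',a\rangle=\langle\xi',Y(e^{zL_1}(-z^{-2})^{L_0}\xi,z^{-1})a\rangle.
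\end{equation*}
These are intertwining operators, and the Jacobi identity holds for $Y(\xi,z_1)$ and $Y(\xi',z_2)$ acting on $V$ \cite[\S5.6]{FHL}. If $\xi,\xi'$ are $L[0]$ eigenvectors whose weights sum to $p$, we obtain a formal series
\begin{equation*}
H=Z(Y[\xi,z]\xi',\tau)=\sum_{w\ge0}f_w(\tau)z^{w-p}=\sum_{n\ge0}q^{n-k}H_n(\zeta),
\end{equation*}
where $f_w$ is a modular form of weight $w$. By the Jacobi identity, $H_n$ is a rational function with poles only at $0,1,\infty$. Its expansions at $\infty$ and at $0$ are
\begin{equation*}
\sum_m\zeta^{-m}\Tr_{V_n}\xi(m)\xi'(-m),\qquad\sum_m\zeta^{-m}\Tr_{V_n}\xi'(-m)\xi(m).
\end{equation*}
Its poles at $0$ and $\infty$ therefore have order at most $n-h$.

We claim that $H$ is the Laurent series of an elliptic function. Give $q^a\zeta^m$ the degree $a+m/2$ in expansions at $\zeta=0$, and the degree $a-m/2$ in expansions at $\zeta=\infty$. Every term of $H$ has degree at least $h/2-k$. By (\ref{eq:wp}), every term of $\wp$ has degree at least $0$, and every term of $\wp'$ or $\wp''$ has degree at least $1/2$.

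Let $E$ be a monomial in $\wp,\wp',\wp''$ of weight $e$, where these have weights $2,3,4$, and suppose that it has at least $2l$ factors $\wp'$ or $\wp''$. Then $\operatorname{Res}_{z=0}EH\,dz$ is a modular form of weight $e+p-1$. By the residue theorem in $\zeta$, it is the difference of the $\zeta^0$ terms of the two expansions of $EH$. Its order is thus at least $l+h/2-k$. For large $l$ it therefore vanishes whenever $e\le8l+7$.

Now fix $\tau$ and let $\mathcal{P}_d$ be the space of polynomials in $\wp$ of degree at most $d$. The polynomials $\wp'^2$ and $\wp''^2$ are coprime of degrees $3$ and $4$, so that
\begin{equation*}
\mathcal{P}_d=\wp'^2\mathcal{P}_{d-3}+\wp''^2\mathcal{P}_{d-4},\qquad d\ge6.
\end{equation*}
Applying this $l$ times shows that $\mathcal{P}_{4l+2}+\wp'\mathcal{P}_{4l+2}$ is spanned by monomials as above with $e\le8l+7$. Hence $\operatorname{Res}_{z=0}EH\,dz=0$ for every elliptic $E$ with poles only on the lattice.

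In particular $H$ has no residue, so subtracting an elliptic function leaves a series which is $O(z)$. A leading term $z^j$ in this series would pair non-trivially with $\wp^{(j-1)}$. The series is therefore zero, which proves the claim. Comparing with (\ref{eq:wp}), the Fourier series of $H$ on $|q|<|\zeta|<1$ is obtained by expanding each $H_n$ at $0$.

Take $\xi,\xi'\in W_h$ with $\langle\xi,\xi'\rangle=1$. Then $H_0=\pm\zeta^h(\zeta-1)^{-2h}$, so $q^{-k}\zeta^h$ occurs in the Fourier series. Since $f_w=0$ for odd $w$, the function $H$ is even and hence invariant under $\zeta\mapsto q/\zeta$. Thus $q^{h-k}\zeta^{-h}$ also occurs. This is impossible for $h<0$. It is also impossible for $h>0$, because $H_h$ has no pole at $0$. So $h=0$.

Finally, take $\xi\in W_0$ and $\xi'\in W_1$. Then $H$ is elliptic by linearity, and $H_0=\langle\xi',L_{-1}\xi\rangle/(\zeta-1)$. The residue vanishes for every $\xi'$, so $L_{-1}\xi=0$. \qed

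\begin{theorem}\label{theorem:holomorphic}
$V$ is holomorphic if and only if it is modular.
\end{theorem}

\textbf{Proof.} If $V$ is holomorphic then $\tilde Z(a,\tau)=\sigma Z(a,\tau)$ for a constant $\sigma$ \cite{Z,DLM}, and $Z(i)>0$ gives $\sigma=1$.

Conversely, let $V$ be modular. It is $C_2$-cofinite by Theorem \ref{theorem:bound}. Hence its finitely generated weak modules have finite length, and its simple modules are ordinary with rational weights \cite{ABD,Mi,H2}. We also recall that a module vector $\xi$ with $L_{-1}\xi=0$ is the image of $\one$ under a module map from $V$ \cite{Li}.

Let $M$ be simple with lowest weight $h$, and choose $r\ge1$ with $rh\in\mathbb{Z}$. Lemma \ref{lemma:module} for the $V^{\otimes r}$-module $M^{\otimes r}$ gives $h=0$. The lemma for $M$ itself then gives $M\cong V$.

Next let $0\to V\to M\to V\to0$ be an extension, and lift $\one$ to a vector $\xi$ of generalized weight zero. Then $L_{-1}\xi\in V_1$ and $2L_0\xi=L_1L_{-1}\xi=0$. Thus $M$ is ordinary, Lemma \ref{lemma:module} gives $L_{-1}\xi=0$, and the extension splits. Every weak module is therefore a direct sum of copies of $V$. \qed

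\section{Unitary Vertex Operator Algebras}
\subsection{Strong Locality.}
The VOA $V$ is unitary if it has an antilinear involutive automorphism $\theta$ for which $(a|b)=\langle\theta a,b\rangle$ is positive definite. Let $\mathcal{H}$ be the Hilbert space completion. Then $V$ is energy bounded if for each $a$ there are $K,p$ with
\begin{equation*}
\|a(m)b\|\le K(1+|m|)^p\|(1+L_0)^pb\|,\qquad b\in V,\ m\in\mathbb{Z}.
\end{equation*}
In that case $Y(a,f)=\sum\hat f_ma(m)$ is closable for $f\in C^\infty(S^1)$. The closures with $f$ supported in an interval $I$ generate a von Neumann algebra $\mathcal{A}(I)$. We call $V$ \emph{strongly local} if it is unitary and energy bounded and the algebras of disjoint intervals commute.

We use the following facts from \cite[Chapters 3, 6, 8 and Appendix B]{CKLW}. Tensor products of strongly local VOAs are strongly local. The algebras $\mathcal{A}(I)$ form a conformal net. If $I$ is the upper semicircle then $\one$ is cyclic and separating for $\mathcal{M}=\mathcal{A}(I)$, the modular group $\Delta^{it}$ is the group of M\"obius dilations of $I$, and the modular conjugation is $J=\theta$.

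In this section $V$ is strongly local. Until Theorem \ref{theorem:main} we also assume that $Z(\tau)$ converges on $\mathbb{H}$. The energy bounds then give the convergence of every $Z(a,\tau)$.

\subsection{Genus One Constraints from Reflection Positivity}
Unitarity makes the trace positive under reflection in one cycle of a rectangular torus. We show that it is also positive under reflection in the other.

We use the natural cone of a von Neumann algebra $\mathcal{N}$ with cyclic separating vector $\Omega$ \cite[\S2.5.4]{BR}. This is the common closure of $\{xJxJ\Omega:x\in\mathcal{N}\}$ and $\Delta^{1/4}\mathcal{N}_+\Omega$. It is self-dual and is preserved by each $xJxJ$.

\begin{lemma}\label{lemma:trace}
$\Tr(xJxJe^{-\beta L_0})\ge0$ for all $x\in\mathcal{M}$ and $\beta>0$.
\end{lemma}

\textbf{Proof.} Let $P$ be either of the positive operators $P_\pm=L_0\pm\frac12(L_1+L_{-1})$. It generates the translations fixing one end point of $I$. For a suitable sign $\epsilon$, the unitaries $U(a)=e^{i\epsilon aP}$ satisfy $U(a)\mathcal{M}U(a)^*\subset\mathcal{M}$ for $a\ge0$, and $\Delta^{it}U(a)\Delta^{-it}=U(e^{-2\pi\epsilon t}a)$. Continuing to $it=1/4$, as in \cite{BDL}, gives
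\begin{equation*}
e^{-aP}\Delta^{1/4}x\one=\Delta^{1/4}U(a)xU(a)^*\one,\qquad x\in\mathcal{M}.
\end{equation*}
Hence $e^{-aP}\otimes1$ preserves the natural cone of $\mathcal{M}\otimes M_n(\mathbb{C})$, where we use the trace on $M_n(\mathbb{C})$. By Trotter's formula and $P_++P_-=2L_0$, so does $e^{-tL_0}\otimes1$. This cone contains the matrices $(x_jJx_lJ\one)_{j,l}$, so that
\begin{equation}
\sum_{j,l}(y_jJy_lJ\one\,|\,e^{-tL_0}x_jJx_lJ\one)\ge0,\qquad x_j,y_j\in\mathcal{M}.\label{eq:CP}
\end{equation}

Now consider the von Neumann algebra generated by the maps $K\mapsto xKy^*$, for $x,y\in\mathcal{M}$, on the Hilbert--Schmidt operators $\mathcal{H}\otimes\overline{\mathcal{H}}$. The projection onto $\one$ is cyclic and separating, with modular conjugation $K\mapsto JKJ$. By Kaplansky's density theorem, the natural cone is the closure of the set of operators
\begin{equation*}
\sum_{j,l}|x_jJx_lJ\one)(y_jJy_lJ\one|.
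\end{equation*}
By (\ref{eq:CP}) and self-duality, this cone contains $e^{-\beta L_0/2}$. It therefore contains $xJxJe^{-\beta L_0/2}$, and the inner product of these two operators is non-negative. \qed

For $a_j\in V_{[w_j]}$ define the functions of the dual channel by
\begin{equation*}
\tilde F(a_1,z_1;\dots;a_n,z_n;\tau)=\tau^{-\sum w_j}F(a_1,z_1/\tau;\dots;a_n,z_n/\tau;-1/\tau).
\end{equation*}
Put $D=q\,\partial/\partial q$. If $x_0-2\pi\im\tau<\re z_j<x_0$ for all $j$, we have the Ward identity
\begin{equation}
D\tilde F(a_1,z_1;\dots;\tau)=\frac1{2\pi i}\int_{x_0}^{x_0+2\pi i}\tilde F(\tilde\omega,z;a_1,z_1;\dots;\tau)\,dz.\label{eq:Ward}
\end{equation}
To see this, extend $F$ from the periods $(2\pi i,2\pi i\tau)$ to arbitrary oriented periods $(\lambda_1,\lambda_2)$ by making it homogeneous of degree $-\sum w_j$. Choose a period parallelogram containing the $z_j$. Let $2\pi iI_l$ be the integral of $F(\tilde\omega,z;\dots)$ along the side $\lambda_l$. The definition of the trace gives $\partial F/\partial\lambda_2=I_1$. Integrating $zF(\tilde\omega,z;\dots)$ around the boundary gives
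\begin{equation*}
\lambda_1I_2-\lambda_2I_1=\sum_j(z_j\partial_{z_j}+w_j)F.
\end{equation*}
Euler's relation now gives $\partial F/\partial\lambda_1=-I_2$. This is (\ref{eq:Ward}) for $(\lambda_1,\lambda_2)=(2\pi i\tau,-2\pi i)$.

For $a\in V_{[w]}$ put $a^*=(-1)^w\theta a$. Fix $0<d<2\pi$ and, for $L[0]$ homogeneous $a,b$, let
\begin{equation*}
\Gamma_{a,b}(\tau)=\tilde F(a^*,d/2;b,-d/2;\tau).
\end{equation*}
This is holomorphic for $2\pi\im\tau>d$.

\begin{lemma}\label{lemma:positive}
There are vectors $e_m(a)$, $m\ge0$, in a Hilbert space with
\begin{equation*}
(e_m(a)|e_n(b))=(D^{m+n}\Gamma_{a,b})(i).
\end{equation*}
Moreover $|\Gamma_{a,a}(i+x)|\le\Gamma_{a,a}(i)$ for all real $x$.
\end{lemma}

\textbf{Proof.} Let $X$ be a polynomial in the closed operators $Y(a,f)$ with $f$ supported in $I$. On its natural domain it is closable and commutes with $\mathcal{M}'$, so its closure is affiliated with $\mathcal{M}$. Apply Lemma \ref{lemma:trace} to $x_n=XE_n$, where $E_n$ is the spectral projection of $|X|$ for $[0,n]$. For a homogeneous unit vector $b$, the term $(x_n^*b|Jx_nJb)$ tends to $(X^*b|JXJb)$. It is bounded by $\|X^*b\|\|XJb\|$, which grows polynomially in $\wt b$. Hence
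\begin{equation*}
\Tr(X\theta X\theta e^{-2\pi L_0})\ge0.
\end{equation*}

Traces of smeared fields are boundary values of $F$, and conjugation by $\theta$ replaces an insertion $(a,z)$ by $(\theta a,\bar z)$. Letting the test functions approach delta functions, we find that the kernel
\begin{equation}
F(\theta a_1,\bar z_1;\dots;\theta a_m,\bar z_m;b_1,z_1';\dots;b_n,z_n';i)\label{eq:kernel}
\end{equation}
is positive semi-definite on finite configurations of insertions at distinct points of the segment $i(0,\pi)$.

Positivity extends to configurations of distinct points in the cylinder $0<\im z<\pi$, $z$ modulo $2\pi$, by the argument of \cite{Gl}. Indeed, write the kernel as a Gram matrix of vectors. Cauchy's estimates for (\ref{eq:kernel}) show that the Taylor series of these vectors converge on every polydisc in the configuration space. That space is connected, so the vectors continue holomorphically along chains of polydiscs. Their inner products remain (\ref{eq:kernel}) by the identity theorem.

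After a rotation, the kernel $\tilde F(a_1^*,-\bar z_1;\dots;b_1,z_1';\dots;i)$ is thus positive semi-definite on $-\pi<\re z<0$. Let $e_m(a)$ be the vector obtained by placing $a$ at $-d/2$ and averaging $m$ copies of $\tilde\omega$ over distinct circles $\re z=\text{constant}$ in $-\pi<\re z<-d/2$. In an inner product of two such vectors, periodicity places all $m+n$ circles in $d/2<\re z<2\pi-d/2$. Applying (\ref{eq:Ward}) to them in order of decreasing real part gives the first assertion.

In particular, the numbers $D^n\Gamma_{a,a}(i)$ are the moments of a positive measure on $\mathbb{R}$, by Hamburger's theorem. Since $\Gamma_{a,a}$ is analytic, this measure has an exponential moment and its Fourier transform is $\Gamma_{a,a}(i+x)$. The inequality follows. \qed

The partition function now controls every 1-point function:

\begin{lemma}\label{lemma:exponents}
Suppose that $\tilde Z(\tau)=\sum_hc_hq^h$ on $\mathbb{H}$, where $h$ runs over a subset of $\frac1r\mathbb{Z}$ which is bounded below. Then every $\tilde Z(a,\tau)$ has such an expansion, involving only exponents $h$ with $c_h\ne0$.
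\end{lemma}

\textbf{Proof.} We have $\Gamma_{\one,a}=\tilde Z(a,\cdot)$. By Lemma \ref{lemma:positive} and the Cauchy--Schwarz inequality, every polynomial $P$ satisfies
\begin{equation*}
|P(D)\tilde Z(a,i)|^2\le\Gamma_{a,a}(i)\sum_h|c_h||P(h)|^2e^{-2\pi h}.
\end{equation*}
By the Riesz representation theorem, $P(D)\tilde Z(a,i)=\sum b_hP(h)e^{-2\pi h}$ for some $b_h$ with $\sum|b_h|^2e^{-2\pi h}/|c_h|<\infty$. Both sums run over the $h$ with $c_h\ne0$.

The series $\sum b_hq^h$ converges for $\im\tau>1/2$ and has the same derivatives at $i$ as $\tilde Z(a,\tau)$, so the two agree there. Thus $\tilde Z(a,\tau)$ is periodic, and its Fourier series converges on all of $\mathbb{H}$. \qed

\subsection{Genus One Constraints from Gap Vectors}
Let $u=\theta u$ be a gap vector of weight $N$. Then $u(m)^*=(-1)^Nu(-m)$. For $a=b=u$ in (\ref{eq:2pt}), the number $(-1)^Nt_{nn'}$ is therefore the squared Hilbert--Schmidt norm of the mode of $u$ from $V_n$ to $V_{n'}$. For $s>0$ put
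\begin{equation*}
K_s=e^{-sL_0}Y(u,1)e^{-sL_0},\qquad g(s)=\|K_s\|^2_{HS}=\sum_{n,n'}(-1)^Nt_{nn'}e^{-2s(n+n')}.
\end{equation*}
The sum is positive, and it converges for every $s>0$ by (\ref{eq:2pt}).

\begin{lemma}\label{lemma:monotone}
The function $g(s)\sinh^{2N}s$ is non-increasing.
\end{lemma}

\textbf{Proof.} Since $u$ is primary, $[L_1-L_{-1},Y(u,1)]=2NY(u,1)$. Hence
\begin{equation*}
e^sL_1K_s-e^{-s}K_sL_1-e^{-s}L_{-1}K_s+e^sK_sL_{-1}=2NK_s.
\end{equation*}
Put $Q=\frac12(L_1+L_{-1})$. The real part of the Hilbert--Schmidt product with $K_s$ gives
\begin{equation*}
(K_s|QK_s+K_sQ)=Ng(s)/\sinh s.
\end{equation*}
We also have $(K_s|L_0K_s+K_sL_0)=-g'(s)/2$.

Decompose $V$ orthogonally into irreducible lowest weight modules for $L_0,L_{\pm1}$. A block of $Y(u,1)$ between two summands is determined by its matrix element between their lowest weight vectors. Since $u$ is a gap vector, the block vanishes unless the lowest weights satisfy $j+j'\ge N$.

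The operator $A=L_0\cosh t-Q\sinh t$ is a M\"obius conjugate of $L_0$, so $A\ge j$ on a summand of lowest weight $j$. Thus $(K_s|AK_s+K_sA)\ge Ng(s)$. Choosing $\sinh t=1/\sinh s$ gives $-g'(s)\ge2Ng(s)\coth s$, as required. \qed

Now let $\tilde G(z,\tau)=\tilde F(u,z;u,0;\tau)$ and $f(\tau)=\tilde G(\pi i,\tau)$. From (\ref{eq:2pt}) we find
\begin{equation}
f(iy)=y^{-2N}e^{2\pi k/y}\,g\left(\frac\pi{2y}\right)>0.\label{eq:fg}
\end{equation}

\begin{lemma}\label{lemma:crude}
There is an absolute constant $B>1$ such that $|f(i+x)|\le B^Nf(i)$ for all real $x$.
\end{lemma}

\textbf{Proof.} The function $\tilde G$ is even and elliptic, so it is a polynomial in $\wp$ of degree at most $N$. By Bernstein's lemma \cite[\S5.5]{R}, such a polynomial is bounded on a disc by $B_0^N$ times its maximum on any continuum in the disc. The constant $B_0$ depends only on the disc and on a lower bound for the diameter of the continuum.

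We apply this to the images under $\wp$ of the segments $[\pi/2,\pi]$ and $\pi i+[0,\pi]$. The constants are uniform in $x$, because $\wp(z,i+x)$ is continuous and periodic in $x$ and non-constant on each segment. We obtain
\begin{align*}
|f(i+x)|&\le B_0^N\max_{\pi/2\le d\le\pi}|\tilde G(d,i+x)|\le B_0^N\max_{\pi/2\le d\le\pi}|\tilde G(d,i)|\\
&\le B_0^{2N}\max_{0\le t\le\pi}|\tilde G(\pi i+t,i)|=B_0^{2N}f(i).
\end{align*}
The second inequality is Lemma \ref{lemma:positive}. The final equality follows from (\ref{eq:2pt}), since all the $t_{nn'}$ have the same sign. \qed

\subsection{$C_2$-Cofiniteness from Differential Equations}
By an MLDE we mean an equation
\begin{equation*}
\mathcal{D}^pZ+\sum_{j<p}g_j\mathcal{D}^jZ=0,
\end{equation*}
where $\mathcal{D}^j$ is the iterated Serre derivative starting from weight zero and $g_j\in\mathbb{C}[E_4,E_6]$ has weight $2(p-j)$. Its only singular point in $|q|<1$ is a regular one at $q=0$, so its formal solutions converge on $\mathbb{H}$. Its solution space is invariant under $SL(2,\mathbb{Z})$.

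\begin{theorem}\label{theorem:main}
For a strongly local VOA $V$ the following are equivalent:
\begin{enumerate}
\item[(a)] $V$ is $C_2$-cofinite.
\item[(b)] $Z(\tau)$ satisfies an MLDE.
\item[(c)] $Z(\tau)$ converges on $\mathbb{H}$ and, for some $r\ge1$, $Z(-1/\tau)$ is a Laurent series in $q^{1/r}$ with finitely many negative terms.
\end{enumerate}
In particular, $V$ is $C_2$-cofinite if $Z(\tau)$ converges to a modular function for a subgroup of finite index in $SL(2,\mathbb{Z})$.
\end{theorem}

\textbf{Proof.} That (a) implies (b) is Zhu's theorem \cite{Z}.

Assume (b). We first show that $k$ is rational, following \cite{AM}. Otherwise $\kappa=k-\sigma k\ne0$ for some field automorphism $\sigma$ of $\mathbb{C}$. The coefficients of $Z$ are integers, so $q^\kappa Z$ satisfies the conjugate MLDE. The modular transforms of $q^\kappa$ then lie in the finitely generated field generated by the two solution spaces. This is impossible, since the functions $\exp(-2\pi i\kappa/(\tau+n))$, $n\in\mathbb{Z}$, are algebraically independent.

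Put $x=1/j(\tau)$, so that $q\in x+x^2\mathbb{Z}[[x]]$. Then $x^kZ$ is a convergent power series in $x$ whose coefficients are rational, with common denominators of at most geometric growth. It satisfies a linear differential equation over $\mathbb{C}(x)$, and hence one over $\mathbb{Q}(x)$. It is thus a $G$-function. By the theorems of Chudnovsky and Katz, the minimal equation of a $G$-function has regular singular points with rational exponents \cite[\S3]{A}.

The same is then true of the minimal equation of $Z$, which is also satisfied by $\tilde Z$. Hence $\tilde Z$ grows at most exponentially as $\im\tau\to\infty$ in vertical strips, and for some $r$ the sequence $\tilde Z(\tau+nr)$, $n\in\mathbb{Z}$, is polynomial in $n$. By Lemma \ref{lemma:positive} with $a=\one$, this sequence is bounded when $\im\tau=1$. So $\tilde Z$ has period $r$, which proves (c).

Finally assume (c), and suppose that $V$ is not $C_2$-cofinite. The VOA $V\otimes V$ is strongly local and satisfies (c). Replacing $V$ by it and using Lemma \ref{lemma:gap}, we may assume that there are gap vectors $u=\theta u$ of arbitrarily large weight $N$.

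Let $\alpha$ be the least exponent in $\tilde Z(\tau)$. The Laurent coefficients of $\tilde G$ at $z=0$ are of the form $\tilde Z(a,\tau)$. By Lemma \ref{lemma:exponents} and (\ref{eq:wp}),
\begin{equation*}
\phi(t)=q^{-\alpha}f(\tau),\qquad t=e^{2\pi i(\tau-i)/r},
\end{equation*}
is therefore holomorphic on the closed unit disc. By Lemma \ref{lemma:crude}, the subharmonic function
\begin{equation*}
\mu(t)=\frac1N\log\left|\frac{\phi(t)}{\phi(1)}\right|
\end{equation*}
is at most $\log B$ on the unit circle.

Put $t_y=e^{-2\pi(y-1)/r}$ and
\begin{equation*}
\psi(y)=2\log\left(y\sinh\frac\pi{2y}\right)=2\log\frac\pi2+\frac{\pi^2}{12y^2}+O(y^{-4}).
\end{equation*}
The function $\psi$ is decreasing. Fix $R>1$. By (\ref{eq:fg}) and Lemma \ref{lemma:monotone},
\begin{equation*}
\mu(t_y)+\psi(y)\le\mu(t_{2R})+\psi(2R)+O(1/N),\qquad1\le y\le2R,
\end{equation*}
where the error depends only on $R,\alpha,k$. Write $\mu_0=\mu(t_{2R})$ and $\delta=\psi(R)-\psi(2R)$. Taking $y=1$ gives $\mu_0\ge-O(1/N)$. Taking $y\le R$ gives $\mu\le\mu_0-\delta+O(1/N)$ on the segment $[t_R,1]$.

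Remove this segment from the disc, and let $\varepsilon$ be the harmonic measure of the unit circle seen from $t_{2R}$. In the disc slit along $[0,1]$, the harmonic measure of the circle seen from $-t$ is $\frac4\pi\arctan\sqrt t$. Moving $t_R$ to $0$ by a M\"obius map thus gives $\varepsilon\le\frac4\pi\sqrt{t_R}$. The two constants theorem \cite[\S4.3]{R} gives
\begin{equation*}
\mu_0\le(1-\varepsilon)(\mu_0-\delta)+\varepsilon\log B+O(1/N).
\end{equation*}
Using $\mu_0\ge-O(1/N)$ and letting $N\to\infty$, we obtain
\begin{equation*}
(1-\varepsilon)\delta\le\varepsilon\log B.
\end{equation*}
But $\delta\sim\pi^2/(16R^2)$ and $\varepsilon=O(e^{-\pi R/r})$ as $R\to\infty$. This contradiction proves (a). \qed

\section{Modular Invariant Partition Functions}
Combining the two previous sections we find:

\begin{theorem}\label{theorem:invariant}
Let $V$ be strongly local, and suppose that $Z(\tau)$ converges on $\mathbb{H}$ with $Z(-1/\tau)=Z(\tau)$. Then $V$ is $C_2$-cofinite and rational and is its own only simple module. Moreover $V_n\subset C_2(V)$ for all $n>3C/4$.
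\end{theorem}

\textbf{Proof.} Put $\epsilon=e^{-2\pi ik}$. Applying (\ref{eq:ST}) to $Z$ gives $\epsilon^3=1$. Let $a\in V_{[w]}$ and $\varphi=Z(a,\cdot)$, and use the slash action of weight $w$. We have $\varphi|T=\epsilon\varphi$, and Lemma \ref{lemma:exponents} gives $\varphi|ST=\epsilon\varphi|S$. Hence
\begin{equation*}
\varphi|S=\varphi|TSTST=\epsilon^2\varphi|S^2T=(-1)^w\varphi.
\end{equation*}
For odd $w$, a second application of $S$ gives $\varphi=0$. Thus $V$ is modular, and Theorems \ref{theorem:bound} and \ref{theorem:holomorphic} apply. \qed

We conclude with the consequences for a strongly local VOA with modular invariant partition function at particular central charges.
\begin{description}
\item[$C=8,16$] By \cite{DM}, $V$ is the lattice VOA of $E_8$, $E_8\oplus E_8$ or $D_{16}^+$.
\item[$C=24$] If $V_1\ne0$ then $V$ is one of the 70 holomorphic VOAs with $V_1\neq0$ on Schellekens' list \cite{S,LS}. If $V_1=0$ then $V$ satisfies the hypotheses of the uniqueness conjecture for the Moonshine module \cite{FLM}.
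\item[$C=32,40$] The partition functions found in \cite{T} for exceptional Griess algebras at these values are modular invariant. Any strongly local realization of them is therefore holomorphic.
\item[$C=24k$] Any strongly local VOA with Witten's extremal partition function \cite{W} is holomorphic. Since a graded complement of $C_2(V)$ strongly generates $V$, it is strongly generated in weights at most $18k$. It also satisfies $L_{-2}^{9k+1}\one\in C_2(V)$.
\end{description}
The last relation is of the kind sought in \cite{G}, but its order is too large to exclude extremal VOAs. Linear growth in $C$ cannot be improved in general. Indeed $\omega\notin C_2(V_{E_8})$, so $L_{-2}^n\one\notin C_2(V)$ for the holomorphic VOA $V=V_{E_8}^{\otimes n}$ of central charge $8n$.

\end{document}
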